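\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb,amsthm,enumitem}
\usepackage[T1]{fontenc}
\usepackage{hyperref}
\numberwithin{equation}{section}
\theoremstyle{plain}
\newtheorem{theorem}[equation]{Theorem}
\newtheorem{proposition}[equation]{Proposition}
\newtheorem{lemma}[equation]{Lemma}
\newtheorem{corollary}[equation]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[equation]{Definition}
\newtheorem{question}[equation]{Question}
\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\B}{\mathcal B}
\newcommand{\F}{\mathcal F}
\newcommand{\h}{\mathcal H}
\newcommand{\J}{\mathcal J}
\newcommand{\W}{\mathcal W}
\newcommand{\Ga}{\Gamma}
\newcommand{\La}{\Lambda}
\newcommand{\la}{\lambda}
\newcommand{\si}{\sigma}
\newcommand{\eps}{\varepsilon}
\newcommand{\acts}{\curvearrowright}
\newcommand{\cat}{\operatorname{CAT}}
\newcommand{\lk}{\operatorname{lk}}
\newcommand{\st}{\operatorname{st}}
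\newcommand{\erk}{\operatorname{erk}}
\newcommand{\spt}{\operatorname{spt}}
\newcommand{\id}{\operatorname{id}}

\begin{document}

\title{Groups quasi-isometric to graph products}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $\Ga$ be a graph whose right-angled Artin group is noncyclic and has finite outer automorphism group. Let $G$ be a graph product over $\Ga$ of infinite finitely generated groups, each of which has finite asymptotic dimension, finite rational cohomological dimension, or finite asymptotic rank. We show that every quasi-isometry of $G$ is close to a unique automorphism of its Davis building, and characterize the groups quasi-isometric to $G$ by geometric actions on blow-ups of the building. We also classify these graph products up to quasi-isometry. The case of infinite cyclic vertex groups is due to Huang and Huang--Kleiner.
\end{abstract}

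\maketitle

\section{Introduction}

\subsection*{Overview}
Huang and Kleiner \cite{HK} described the groups quasi-isometric to a right-angled Artin group (RAAG) with finite outer automorphism group. They are the groups acting geometrically on a cube complex that fibers over the Davis building, with products of lines as fibers. A RAAG is a graph product of copies of $\Z$. We extend their theorem, over the same class of graphs, to graph products of infinite finitely generated groups that are finite dimensional in a weak sense. No curvature or finite presentability assumption is made on the vertex groups, and they may themselves be direct products, free products or graph products.

\subsection*{Background}
The argument of \cite{HK} starts from the fact that quasi-isometries of these RAAG's preserve the building \cite{BKS,Hua}, which rests on the structure of quasiflats in $\cat(0)$ cube complexes. For other vertex groups the closest earlier results are the following.
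\begin{enumerate}[label=(\roman*)]
\item Huang, Kleiner and Stadler classified, up to quasi-isometry, the graph products of rank one right-angled Coxeter groups over atomic graphs. They expected such rigidity to hold more generally \cite[Corollary A.3, Remark A.4]{HKS}.
\item Escalier and Horbez \cite{EH} classified graph products of countably infinite groups up to measure equivalence, over the graphs considered here. They pointed out that no quasi-isometric analogue was known.
\item Replacing the vertex groups by bi-Lipschitz equivalent groups does not change the bi-Lipschitz type of a graph product \cite[Theorem 8.22]{Gen}.
\end{enumerate}
For general RAAG's, quasi-isometries preserve maximal join subgroups \cite{AGM}. The use of branching to straighten quasiflats in cube complexes is developed in \cite{BBP}.

\subsection*{The setup}
Let $\Ga$ be a finite simplicial graph with vertex set $V$. For $\La\subset V$, let $\La^\perp$ be the set of vertices adjacent to all of $\La$. Put $\lk(v)=\{v\}^\perp$ and $\st(v)=\lk(v)\cup\{v\}$. We call $\Ga$ \emph{rigid} if $|V|\geq2$ and:
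\begin{enumerate}
\item[(R1)] $\lk(v)\not\subset\st(w)$ whenever $v\neq w$.
\item[(R2)] $V\setminus\st(v)$ spans a connected subgraph for every $v$.
\end{enumerate}
By \cite{Ser,Lau}, this says that the RAAG of $\Ga$ is noncyclic and has finite outer automorphism group.

Throughout, $G$ is the graph product over $\Ga$ of infinite finitely generated groups $G_v$, and $G'$ is a second such product over a graph $\Ga'$. The subgroup generated by the $G_v$ with $v\in\La$ is $G_\La$. A coset $xG_\La$ is a \emph{standard coset of type $\La$}. It is a \emph{standard flat} if $\La$ is a clique, possibly empty, and a \emph{vertex coset} if $\La$ is a single vertex. The \emph{Davis building} $|\B|$ is the $\cat(0)$ cube complex whose cubes are the intervals in the poset of standard flats \cite{Dav}. A bijection $G\to G'$ is \emph{flat-preserving} if it and its inverse carry standard flats onto standard flats. Such a map induces an isomorphism of Davis buildings.

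\begin{definition}
The \emph{essential rank} $\erk(K)$ of a finitely generated group $K$ is the supremum of the integers $m$ with the following property. For some $L$ and arbitrarily large $n$, there is an $L$-Lipschitz map $\{0,\dots,n\}^m\to K$ under which opposite faces have images at distance at least $n/L$.
\end{definition}

The essential rank is at most each of the asymptotic dimension, the rational cohomological dimension and the asymptotic rank (Lemma \ref{lem_erk}). Thus it is finite for hyperbolic, $\cat(0)$ and polycyclic groups, for lamplighter groups $(\Z/2)\wr\Z^n$, and for groups that virtually have a finite dimensional classifying space. We call $G$ \emph{admissible} if $\Ga$ is rigid and every $G_v$ has finite essential rank.

\subsection*{Rigidity and flexibility}
An $L$-quasi-isometry is one whose multiplicative and additive constants are both at most $L$.

\begin{theorem}\label{thm_vertex}
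Let $f:G\to G'$ be an $L$-quasi-isometry between admissible graph products. There is a unique flat-preserving bijection $\bar f:G\to G'$ at finite sup distance from $f$. This distance is bounded in terms of $L$, $G$ and $G'$.
\end{theorem}

Neither condition on the graph can be dropped. If (R1) fails, a transvection of the RAAG sends a vertex coset to a line that is close to no vertex coset. If (R1) holds and (R2) fails at $v$, choose $a,c$ in different components of $V\setminus\st(v)$, and conjugate the component of $c$ by $1\neq g\in G_v$. This automorphism carries the intersecting cosets $G_{\st(a)},G_{\st(c)}$ close to the disjoint cosets $G_{\st(a)},gG_{\st(c)}$. No flat-preserving bijection does this; see Section \ref{sec_vertex}.

\subsection*{The main results}
A \emph{wall} $J$ of type $v$ is a class $\{xhG_v\mid h\in G_{\lk(v)}\}$ of parallel vertex cosets. Its members are canonically identified with one another, and we denote the resulting copy of $G_v$ by $G_J$. Each standard flat $E$ is the product of the $G_J$ for the walls $J$ having a member in $E$.

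We use the blow-ups of \cite[Section 8]{HK}. \emph{Blow-up data} consist of a geodesic space $Z_J$ and a map $\phi_J:G_J\to Z_J$ for each wall. Let $M_J\supset G_J$ be the mapping cylinder of $\phi_J$, with edges of length one. For a standard flat $E=\prod G_J$ put $Y_E=\prod M_J$. An inclusion $E\subset E'$ gives an inclusion $Y_E\subset Y_{E'}$, and the \emph{blow-up} $Y$ is the union of the $Y_E$, with its length metric. Collapsing each $Z_J$ to a point gives a map $q:Y\to|\B|$, whose fiber over the vertex $E$ is $\prod Z_J$.

If a group $H$ acts on $G$ by flat-preserving bijections, it acts on $\bigsqcup_J G_J$. The data are \emph{equivariant} if $H$ acts compatibly on $\bigsqcup_J Z_J$ by isometries. In that case $H$ acts on $Y$ and $q$ is equivariant.

The data are \emph{graphical} if each $\phi_J$ is a bijection onto the vertex set of a connected locally finite graph $Z_J$, and this vertex set is bi-Lipschitz equivalent to $G_J$, not necessarily through $\phi_J$. Then $Y$ is a cube complex and $q$ is cubical.

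\begin{theorem}\label{thm_action}
Let $G$ be admissible, and let $H\acts G$ be a quasi-action of an arbitrary group. Then the quasi-action is at bounded distance from an action by flat-preserving bijections. For this action there are equivariant graphical blow-up data such that $Y$ is uniformly locally finite and $H\acts G$ is quasiconjugate to the cubical action $H\acts Y$.
\end{theorem}

\begin{theorem}\label{thm_main}
Let $G$ be admissible. A finitely generated group $H$ is quasi-isometric to $G$ if and only if it has an action on $G$ by flat-preserving bijections, with equivariant graphical blow-up data, such that $H\acts Y$ is geometric.
\end{theorem}

The graphs $Z_J$ may be replaced by any equivariant family of uniformly quasi-isometric models (Lemma \ref{lem_blowup}). When every $G_v$ is $\Z$, one can take lines by \cite[Proposition 1.13]{HK}, and this gives the geometric models of \cite[Theorems 1.5 and 1.6]{HK}. Other choices give:

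\begin{corollary}\label{cor_cat0}
Suppose $\Ga$ is rigid, and let $H$ be a finitely generated group quasi-isometric to $G$.
\begin{enumerate}[label=(\alph*)]
\item If each $G_v$ is free, or is the fundamental group of a closed hyperbolic manifold of dimension $2$ or $3$, then $H$ acts geometrically on a $\cat(0)$ cube complex.
\item If each $G_v$ is free, is free abelian, or acts geometrically on a symmetric space of noncompact type, then $H$ acts geometrically on a proper $\cat(0)$ space.
\end{enumerate}
\end{corollary}

\subsection*{Further results}
For admissible graph products we obtain the quasi-isometric counterpart of the classification in \cite{EH}.

\begin{corollary}\label{cor_class}
Two admissible graph products $G,G'$ are quasi-isometric if and only if there is a graph isomorphism $\alpha:\Ga\to\Ga'$ such that $G_v$ is bi-Lipschitz equivalent to $G'_{\alpha(v)}$ for every $v$.
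\end{corollary}

Here one cannot replace bi-Lipschitz equivalence by quasi-isometry. The group $(\Z/2)\wr\Z$ is not bi-Lipschitz equivalent to its index three subgroup $(\Z/2)^3\wr\Z$ \cite{Dym}. Hence the graph products of these two groups over a pentagon are not quasi-isometric.

Part of the argument allows separating stars. Under a weakening of (R2), quasi-isometries still preserve the walls and their crossing relation (Theorem \ref{thm_walls}).

\subsection*{Open questions}
We have not been able to remove the hypothesis on the vertex groups.

\begin{question}
Does Theorem \ref{thm_vertex} hold for vertex groups of infinite essential rank, such as $\Z\wr\Z$ or Thompson's group $F$?
\end{question}

The hypothesis enters only through Theorem \ref{thm_split}.

\subsection*{Discussion of the proofs}
The vertex groups need not contain quasiflats of top dimension, and their asymptotic cones need not be simply connected. We therefore work with separating sets. If $\La\subset V$ has at least two vertices and is not a join, then a limit of cosets of type $\La^\perp$ separates the cone and has uncountably many disjoint collars. These \emph{separators} sweep out \emph{sheets} $\R\times A$.

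The main step shows that, under a limit of quasi-isometries, the separators of the target cannot cut a sheet of the source obliquely. We take a cube of maximal dimension witnessing the contrary, fold it into a collar, and slice the result. The statement is a relative of the product rigidity theorems in \cite{KL97,KKL}, and the slicing is an elementary form of the slicing of currents \cite{AK}.

It follows that a separator either is carried onto a separator, or has its sheet carried along a single vertex group of the target. The second case produces a set of vertices of $\Ga$ that could be collapsed to one vertex, and (R2) rules this out. Collapsible subgraphs play a similar role in \cite{EH}. The passage from cones back to groups follows the scheme of \cite{KL97}, and the reconstruction of the building follows \cite{Hua}.

\subsection*{Organization of the paper}
Sections \ref{sec_notation} and \ref{sec_prelim} contain notation and background. Section \ref{sec_height} constructs separators, sheets and folds, and Section \ref{sec_split} proves the splitting theorem. These sections make no assumption on the graphs. Section \ref{sec_cones} proves rigidity in the cones, and Section \ref{sec_vertex} proves Theorem \ref{thm_vertex}. The remaining results are deduced in Section \ref{sec_actions}.

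\section{Index of notation}\label{sec_notation}
\begin{itemize}
\item $N(J)$, $\pi_J$, $d_J$: the carrier, projection and pseudometric of a wall $J$ (Section \ref{subsec_walls}).
\item $p_C$, $P(C)$: the projection to a coset $C$, and its parallel set (Section \ref{subsec_walls}).
\item $X$, $X'$: asymptotic cones of $G$, $G'$ (Section \ref{subsec_cones}).
\item $\si$, $\tau$: height functions (Definition \ref{def_height}).
\item $\ell_x$, $A_x$: the line and the separator through a point $x$ of a sheet (Section \ref{subsec_sheets}).
\item $\si_j$, $U_j$, $\Phi$: collar functions, the sets where they are positive, and folds (Section \ref{subsec_sheets}).
\item $\W(x)$: the set of walls whose carriers contain $x\in G$.
\end{itemize}
The \emph{join factors} of $\La\subset V$ are the components of the complement of the graph spanned by $\La$. We call $\La$ \emph{irreducible} if it has one join factor and at least two vertices.

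\section{Preliminaries}\label{sec_prelim}

\subsection{Walls and projections}\label{subsec_walls}
Give each $G_v$ a finite generating set, and give $G$ the word metric $d$ of their union. Every standard coset $C$ is convex and has a $1$-Lipschitz nearest point projection $p_C$. The point $p_C(x)$ lies on a geodesic from $x$ to any given point of $C$. In particular, finitely many pairwise intersecting standard cosets have a common point.

The \emph{carrier} $N(J)=xG_{\st(v)}$ of a wall $J$ is the union of its members. Projection to any member defines the same map $\pi_J:G\to G_J$. Put $d_J(x,y)=d(\pi_Jx,\pi_Jy)$. The wall $J$ \emph{cuts} $C$ if $C$ contains a member of $J$. Distinct walls $J,K$ \emph{cross} if $J$ cuts $N(K)$; equivalently, their carriers meet and their types are adjacent.

The next three facts are standard consequences of the normal form in \cite{Gre}; see also \cite[Section 8]{Gen} and \cite[Section 3.4]{HK}.
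\begin{enumerate}
\item[(W1)] If $x^{-1}y=s_1\cdots s_k$ is a reduced word with $s_i\in G_{v_i}$, then the walls $J_i$ of the cosets $xs_1\cdots s_{i-1}G_{v_i}$ are distinct, $d_{J_i}(x,y)=|s_i|$, and $d_J(x,y)=0$ for all other walls. Moreover $d=\sum_Jd_J$. Thus an edge of the Cayley graph changes exactly one $\pi_J$. It then lies in $N(J)$, and we say it is \emph{dual} to $J$.
\item[(W2)] If $J$ cuts $C$ then $\pi_J\circ p_C=\pi_J$. Otherwise $\pi_J$ is constant on $C$.
\item[(W3)] If $C,D$ are standard cosets, so is $p_C(D)$, and it is cut by exactly the walls that cut both. Cosets cut by the same walls are called \emph{parallel}. Those parallel to $C=xG_\La$ are the $xhG_\La$ with $h\in G_{\La^\perp}$. Their union is $P(C)\cong C\times G_{\La^\perp}$.
\end{enumerate}
Comparing the two sides wall by wall, we get
\begin{equation}\label{eq_bridge}
d(z,p_C(D))\leq d(z,C)+d(z,D).
\end{equation}
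In the same way, each point of $p_C(D)$ is at distance $d(C,D)$ from $D$, and $d(C,D)$ is the sum of $d_J(C,D)$ over the walls cutting neither coset.

If $J\neq K$ do not cross, then every $z\in G$ satisfies
\begin{equation}\label{eq_nested}
\pi_J(z)=\pi_J(N(K))\quad\text{or}\quad\pi_K(z)=\pi_K(N(J)).
\end{equation}
Indeed, $\pi_J$ is constant on a geodesic from $z$ to $p_{N(J)}(z)$, and if the second equality fails this geodesic meets $N(K)$.

\subsection{Asymptotic cones}\label{subsec_cones}
Fix a nonprincipal ultrafilter $\omega$, scaling factors $\la_n\to\infty$ and basepoints, and let $X$ be the asymptotic cone of $G$. Limits in $n$ are $\omega$-limits, and assertions about $n$ are meant for $\omega$-almost all $n$.

A \emph{coset of $X$} is a nonempty limit $C$ of standard cosets $C_n$. The projections $p_C$, the parallel sets $P(C)=C\times C^\perp$, and the pseudometrics
$$d_v=\sum_{J\text{ of type }v}d_J$$
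pass to the limit. The pseudometric $d_v$ is unbounded on $C$ if $v$ is in the type of $C$, and vanishes on $C$ otherwise. From (W3) and (\ref{eq_bridge}) we obtain:

\begin{lemma}\label{lem_cosets}
Let $C,D$ be cosets of $X$, and let $E$ be a set lying in bounded neighborhoods of both.
\begin{enumerate}
\item $E$ lies in a bounded neighborhood of the coset $p_C(D)$. If $C\cap D\neq\emptyset$ then $p_C(D)=C\cap D$.
\item If $d_v$ is unbounded on $E$ for each $v$ in the type of $C$, then every wall cutting $C_n$ cuts $D_n$. If in addition $C\cap D\neq\emptyset$, then $C\subset D$.
\end{enumerate}
\end{lemma}

In particular, two cosets of $X$ are parallel exactly when their Hausdorff distance is finite. Two vertex cosets are parallel as soon as some unbounded set lies in bounded neighborhoods of both.

\subsection{Essential rank}
The \emph{asymptotic rank} of a group is the supremum of the $m$ such that a compact subset of $\R^m$ of positive measure admits a bi-Lipschitz embedding in one of its asymptotic cones \cite{Wen}.

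\begin{lemma}\label{lem_erk}
The essential rank of a finitely generated group $K$ is at most its asymptotic dimension, at most its asymptotic rank, and at most its rational cohomological dimension.
\end{lemma}

\begin{proof}
Let $u_n:\{0,\dots,n\}^m\to K$ be as in the definition of $\erk$. Take a uniformly bounded cover of $K$ such that each set of diameter at most $Lm$ lies in a member. Assign each unit cube of $[0,n]^m$ to a member containing the image of its vertices. For large $n$ this gives a closed cover of $[0,n]^m$ in which no set meets opposite faces. By Lebesgue's theorem its multiplicity exceeds $m$. This gives the first bound.

Let $g_n:K\to\R^m$ have as $i$th coordinate the distance to the image of the face $\{x_i=0\}$. The piecewise linear extension of $g_n\circ u_n$ has degree one over $(0,n/L)^m$. The rescaled limit of $g_n\circ u_n$ therefore has image of positive measure, so it is bi-Lipschitz on some compact set of positive measure. So is the limit of $u_n$. This gives the second bound.

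Suppose $m$ exceeds the rational cohomological dimension. Factoring the rational bar resolution through a projective resolution of length less than $m$ gives an equivariant operator $T$ with $\id=\partial T+T\partial$ in degree $m$. By equivariance, $T$ moves simplices of bounded diameter a bounded distance. So the fundamental chain of $u_n$ is homologous to a chain of bounded simplices lying near the image of the boundary. Pushing forward by $g_n$ contradicts the degree statement.
\end{proof}

An \emph{internal cube} in $X$ is a map $u:Q\to X$, defined on a Euclidean box, which is the limit of maps $u_n:Q\to G$ satisfying
$$d(u_n(p),u_n(q))\leq L(\la_n|p-q|+1)$$
for some constant $L$. Internal cubes are Lipschitz. By a diagonal argument, a uniform limit of internal cubes with a common constant is internal.

\begin{lemma}\label{lem_rank}
Let $u:Q\to X$ be an internal cube of dimension $m$, and let $g:u(Q)\to\R^m$ be Lipschitz. If the Jacobian of $g\circ u$ is nonzero on a set of positive measure, then $m\leq\sum_v\erk(G_v)$.
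\end{lemma}

\begin{proof}
By metric differentiation \cite{Kir}, at almost every $q_0\in Q$ there are seminorms $\|\cdot\|_v$ with
$$d_v(u(p),u(q))=\|p-q\|_v+o(|p-q_0|+|q-q_0|).$$
Choose such a point where $g\circ u$ has invertible derivative. Then $\sum_v\|\cdot\|_v$ is a norm. So $m\leq\sum_vm_v$, where $m_v$ is the largest dimension of a subspace on which $\|\cdot\|_v$ is a norm. We show that $m_v\leq\erk(G_v)$. Since $G_v$ is infinite, we may assume $m_v\geq2$.

Restrict $u$ to smaller and smaller cubes at $q_0$ in the direction of such a subspace, and pass to a diagonal sequence. This gives an internal cube $u'=\lim u'_n$ in another cone of $G$ with $d_v(u'(p),u'(q))=\|p-q\|_v$.

The metric space associated with $(G,d_v)$ is the vertex set of a union of Cayley graphs of $G_v$, one for each wall of type $v$. They are glued at points in the pattern of the Bass--Serre tree of $G=G_{V\setminus\{v\}}*_{G_{\lk(v)}}G_{\st(v)}$. The cones of this union are tree-graded with respect to limits of these graphs, so a path connected subset without cut points lies in one such limit \cite[Theorem 3.30, Lemma 2.15]{DS}. Hence there are walls $J_n$ for which $\pi_{J_n}\circ u_n'$ converges to an embedding of a normed $m_v$-cube. Restricting to grids proves the claim.
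\end{proof}

\section{Height functions}\label{sec_height}

\subsection{Chains of walls}
A \emph{chain} along an oriented geodesic $\beta$ in $G$ is a set $\J$ of pairwise noncrossing walls, each dual to a finite nonempty set of edges of $\beta$. For $J\in\J$ let $J^-$ and $J^+$ be the first and last values of $\pi_J$ on $\beta$, and put $w_J=d(J^-,J^+)$.

If $K\in\J\setminus\{J\}$, then $\pi_J$ is constant on $N(K)$ and $\pi_K$ is constant on $N(J)$. So the edges of $\beta$ dual to one of them all precede those dual to the other, and this orders $\J$. If $J<K$ then $\pi_J(N(K))=J^+$ and $\pi_K(N(J))=K^-$. It follows from (W2) that a wall crossing two walls of $\J$ crosses all the walls of $\J$ between them.

Define a $1$-Lipschitz function on $G$, up to an additive constant, by
$$\si_\J(z)=\sum_{J\in\J}\min\{d(\pi_Jz,J^-),w_J\}.$$
Differences of its values are finite sums, so this also makes sense for infinite chains. As $\beta$ runs through the edges dual to $J$, the function $\si_\J$ runs through an interval $[a_J,b_J]$ of length $w_J$.

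By (\ref{eq_nested}), if $\pi_Jz\neq J^-$ then $\pi_Kz=K^+$ for all $K<J$. Similarly, if $\pi_Jz\neq J^+$ then $\pi_Kz=K^-$ for all $K>J$. Therefore
\begin{equation}\label{eq_levels}
\si_\J(z)\leq a_J\ \Rightarrow\ \pi_Jz=J^-,\qquad
\si_\J(z)>b_J\ \Rightarrow\ \pi_Jz=J^+.
\end{equation}
For a sequence of chains $\J_n$, the \emph{level} of a sequence $J_n\in\J_n$ is $\lim a_{J_n}/\la_n$.

\begin{definition}\label{def_height}
A \emph{separator} is a coset of $X$ of type $\La^\perp$, where $\La$ is irreducible.

Let $\La$ be irreducible, and let $\beta_n$ be geodesics in cosets of type $\La$, with nonempty limit $\beta$. Let $\J_n$ be chains along $\beta_n$ with $\sup_{J\in\J_n}w_J=o(\la_n)$. Assume that $\si=\lim\si_{\J_n}/\la_n$ is finite, that $\si(X)=\si(\beta)$, and that:
\begin{enumerate}
\item[($*$)] if $J_n,K_n\in\J_n$ have distinct finite levels, then every wall crossing both has type in $\La^\perp$.
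\end{enumerate}
Then $\si$ is a \emph{height function}. The \emph{separators of $\si$} are the limits of cosets $b_nG_{\La^\perp}$ with $b_n\in\beta_n$. They are parallel to one another, and their union $\beta\times A$ is the \emph{strip} of $\si$.
\end{definition}

A height function is $1$-Lipschitz and nondecreasing along $\beta$. By (W2) it is constant on every coset parallel to its separators.

\begin{lemma}\label{lem_frontier}
The frontier of $\{\si>s\}$ lies in the separator through the last point of $\beta$ where $\si=s$. The frontier of $\{\si<s\}$ lies in the separator through the first such point. In particular, $\si$ is locally constant off its strip.
\end{lemma}

\begin{proof}
Let $J_n<K_n$ have distinct levels, and put $C_n=p_{N(K_n)}(N(J_n))$. By ($*$) the type of $C_n$ is contained in $\La^\perp$. Every wall cutting a coset $b_nG_{\La^\perp}$ with $b_n\in\beta_n$ cuts both carriers, and hence cuts $C_n$. So $C=\lim C_n$ is parallel to the separators of $\si$.

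Let $z$ be in the frontier of $\{\si>s\}$. The last point $b$ of $\beta$ where $\si=s$ is also in this frontier. Given $\eps>0$, choose $z',b'\in\{\si>s\}$ within $\eps$ of $z,b$. Choose $J_n<K_n$ with distinct levels strictly between $s$ and $\min\{\si(z'),\si(b')\}$. By (\ref{eq_levels}), both $z$ and $b$ are within $\eps$ of both limit carriers. By (\ref{eq_bridge}) they are within $2\eps$ of $C$. So $z$ is within $4\eps$ of the separator through $b$. The second assertion is proved in the same way.
\end{proof}

A value $s$ of $\si$ is \emph{ordinary} if it is taken at only one point of $\beta$. We write $S_s$ for the separator through that point. All but countably many values are ordinary.

\subsection{Sheets, collars and folds}\label{subsec_sheets}
Let $\La$ be irreducible. Choose a periodic sequence $(v_i)_{i\in\Z}$ that visits every vertex of $\La$, and in which consecutive vertices are distinct and nonadjacent. Choose generators $1\neq s_i\in G_{v_i}$.

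Let $(x_n)$ represent a point of $X$, and let $\beta_n$ be the geodesic through $x_n$ that reads $\cdots s_0s_1s_2\cdots$. Its walls $J_i$ are pairwise noncrossing. For consecutive walls this follows from their types. If $k\geq i+2$, then by induction $\pi_{J_{i+1}}$ takes different constant values on $N(J_i)$ and $N(J_k)$, so these carriers are disjoint.

Thus the walls of $\beta_n$ form a chain. It satisfies ($*$), because a wall crossing a full period has type in $\La^\perp$. The strip of the resulting height function $\tau$ is a \emph{sheet of type $\La$ based at $(x_n)$}. We write it as $\R\times A$, where $A=\lim x_nG_{\La^\perp}$ and $\tau(t,a)=t$. By Lemma \ref{lem_frontier}, the sheet is exactly the set of points where $\tau$ is not locally constant.

For $x=(t,a)$ put $\ell_x=\R\times\{a\}$ and $A_x=\{t\}\times A$. The $\ell_x$ are the \emph{lines} of the sheet. Each $d_v$ with $v\in\La$ is unbounded on them. Every separator is a separator of some sheet.

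\begin{lemma}\label{lem_collars}
For every separator $S$ there is an uncountable family of height functions $\si_j\geq0$ with the following properties. The strip of $\si_j$ has the form $[0,\infty)\times S$, with $\{0\}\times S=S$ and $\si_j(e,x)=e$. The sets $U_j=\{\si_j>0\}$ are pairwise disjoint.
\end{lemma}

\begin{proof}
Write $S=\lim x_nG_{\La^\perp}$. Let $j=(h_n)$ be a sequence in $G_{v_1}$ with $|h_n|\leq\sqrt{\la_n}$. There are uncountably many such sequences up to equality $\omega$-almost everywhere. Let $\si_j$ be the height function of the rays that start at $x_nh_n$ and read $s_2s_3\cdots$.

Let $J_n$ be the wall of $x_nG_{v_1}$. If $z=(z_n)\in U_j$, then (\ref{eq_levels}) and (\ref{eq_nested}), applied to the first wall of the ray, give $\pi_{J_n}(z_n)=\pi_{J_n}(x_nh_n)$. So $z$ determines $j$.
\end{proof}

We call these strips the \emph{collars} of $S$. A separable subset of $X$ meets only countably many of the sets $U_j$.

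Let $s$ be an ordinary value of a height function $\si$, and let $S=S_s$. A \emph{side} of $S$ is a nonempty set $W$ of the form $\{\si>s\}$ or $\{\si<s\}$. For example, each $U_j$ is a side of $S$, for the function $\si_j$. The \emph{fold} with side $W$ into the collar $j$ is the map
$$\Phi(x)=\begin{cases}x,& x\in W\cup S,\\ (d(x,S),p_S(x))\in[0,\infty)\times S,& x\notin W\cup S.\end{cases}$$
It is Lipschitz, since the two formulas agree on $S$ and every path leaving $W$ meets $S$. Each point is either fixed or sent into $U_j$.

\begin{lemma}\label{lem_internal}
If $u$ is an internal cube and $\Phi$ is a fold, then $\Phi\circ u$ is internal.
\end{lemma}

\begin{proof}
We treat $W=\{\si>s\}$; for the other side, reverse the chain. Given $\eps>0$, choose $J_n<K_n$ in the chain of $\si$, with distinct levels in $(s,s+\eps)$. Put $C_n=p_{N(K_n)}(N(J_n))$. By the proof of Lemma \ref{lem_frontier}, $\lim C_n$ is parallel to $S$, at a distance $\eps'$ that tends to $0$ with $\eps$.

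Define $q_n(z)=p_{N(K_n)}(z)$ if $\pi_{K_n}z=K_n^-$, and $q_n(z)=z$ otherwise. This map is $1$-Lipschitz, since an edge that changes $\pi_{K_n}$ lies in $N(K_n)$. Let $\delta_n(z)$ be the distance from $z$ to the set $\{\pi_{J_n}\neq J_n^-\}$. If $\delta_n(z)>0$, then $\pi_{K_n}z=K_n^-$ and a geodesic from $z$ to $p_{N(K_n)}(z)$ meets $N(J_n)$. Hence $q_n(z)=p_{C_n}(z)$ in this case.

Let $\alpha_n$ be an edge path in $G_{\La^{\perp\perp}}$, starting at $1$, such that right multiplication by $\alpha_n(i)$ first moves $C_n$ by a shortest route to the start of the collar, and then moves it along the collar. The map
$$\Phi_n(z)=q_n(z)\,\alpha_n(\delta_n(z))$$
is $2$-Lipschitz. Let $\Phi^\eps$ be its limit.

By (\ref{eq_levels}), $\Phi^\eps$ is the identity on $\{\si\geq s+\eps\}$. On $\{\si\leq s\}$ we have $d(\cdot,S)\leq\lim\delta_n/\la_n\leq d(\cdot,S)+\eps'$, so there $\Phi^\eps$ is within $\eps'$ of $\Phi$. Finally, the points of a fixed compact set at which $s<\si<s+\eps$ approach $S$ as $\eps\to0$. So $\Phi^\eps\circ u\to\Phi\circ u$ uniformly, and the cubes $\Phi^\eps\circ u$ are internal with a common constant.
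\end{proof}

\subsection{Separating points}

\begin{lemma}\label{lem_decomp}
Let $x,y\in X$. Either some height function takes different values at $x$ and $y$, or there is a geodesic from $x$ to $y$ which is covered, up to measure zero, by countably many subsegments lying in vertex cosets.
\end{lemma}

\begin{proof}
Join representatives $x_n,y_n$ by a geodesic $\gamma_n$ that spells the syllables of a reduced word one after another. For each $k$, the $k$th longest syllable converges to a segment, possibly degenerate, in a vertex coset. These segments have disjoint interiors. If their lengths add up to $d(x,y)$ we are done.

Otherwise there is $\delta>0$ such that, for every $\eps>0$, the syllables of length at most $\eps\la_n$ have total length at least $\delta\la_n$. The same then holds for some sequence $\eps_n\to0$. Walls of the same type do not cross. So for some $v$, the walls of the short syllables of type $v$ form chains $\J_n$ with $\sup w_J=o(\la_n)$, whose levels fill a nondegenerate interval.

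For $s$ in this interval choose $J_n(s)\in\J_n$ of level $s$. For $s<s'$ let $\Xi(s,s')\subset\lk(v)$ be the set of types of the walls crossing both $J_n(s)$ and $J_n(s')$. This set can only grow when $[s,s']$ shrinks. Choose $s_0<s_1$ with $\Xi=\Xi(s_0,s_1)$ maximal. Then $\Xi(s,s')=\Xi$ for all subintervals of $[s_0,s_1]$.

Put $N_i=N(J_n(s_i))$. The cosets $p_{N_0}(N_1)$ and $p_{N_1}(N_0)$ are parallel and have type $\Xi$. Let $b_n$ be the projection to $N_0$ of a point of $\gamma_n\cap N_1$, and let $\beta_n$ be a geodesic from $b_n$ to $p_{N_1}(b_n)$. It is a shortest path from $N_0$ to $N_1$, and it lies in $b_nG_{\Xi^\perp}$.

Let $\La$ consist of $v$ and the types of the edges of $\beta_n$. Then $\Xi\subset\La^\perp$. Conversely, the cosets of type $\La^\perp$ through the two ends of $\beta_n$ are parallel and lie in $N_0$ and $N_1$. So $\Xi=\La^\perp$.

As $\beta_n$ is shortest, the element it spells has no nontrivial prefix in $G_{\st(v)}$. This element is nontrivial, so $\La\neq\{v\}$. A join factor of $\La$ not containing $v$ would give a nontrivial prefix in $G_{\lk(v)}$. Hence $\La$ is irreducible.

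The walls of $\J_n$ strictly between $J_n(s_0)$ and $J_n(s_1)$ form a chain along $\beta_n$, with the same values $J^\pm$ and the same order. It satisfies ($*$) by the choice of $\Xi$. Its height function $\si$ has $\si(y)-\si(x)=s_1-s_0$.
\end{proof}

\section{The splitting theorem}\label{sec_split}

From now on the vertex groups of $G$ and $G'$ have finite essential rank. In this section and the next, we fix a sequence of $L$-quasi-isometries $G\to G'$. We identify the cones $X$ and $X'$ through its limit, which is a bi-Lipschitz homeomorphism. The two cones have the same internal cubes. Every statement remains true when their roles are exchanged.

\begin{theorem}\label{thm_split}
Let $\R\times A$ be a sheet of $X$ and let $\si_0$ be a height function of $X'$. Then the restriction of $\si_0$ to $\R\times A$ depends on only one of the two coordinates.
\end{theorem}

Let $\tau$ be the height function of the sheet and put $r=p_A$. Then $(\tau,r)$ retracts $X$ onto $\R\times A$, and $\tau$ is locally constant off the sheet.

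\subsection{Closed forms}
Let $O$ be the open set of those $a\in A$ for which $\si_0(\cdot,a)$ is nonconstant. We may assume $O\neq\emptyset$. It suffices to show that every function $\si_0(t,\cdot)$ is locally constant on $O$. For then $\si_0(\cdot,a)$ is independent of $a$ on a component of $O$, so this component is open and closed in $A$.

Let $\F$ be the set of height functions of $X'$ whose separators are parallel to those of $\si_0$. It contains the collar functions of the separators of its members. Since $\si_0$ is constant on all these separators,
\begin{equation}\label{eq_notin}
\text{no separator of a member of $\F$ contains $\R\times\{a\}$ with $a\in O$.}
\end{equation}
Let $\h$ be the set of functions $\si(t,\cdot)$ on $A$, with $\si\in\F$ and $t\in\R$. We assume that some member of $\h$ is not locally constant on $O$, and derive a contradiction.

Let $m$ be the largest integer for which there are an internal $m$-cube $u$ with image in $O$, a function $h\in\h$, and a Lipschitz map $g:A\to\R^{m-1}$, such that $(h,g)\circ u$ has nonzero Jacobian on a set of positive measure. Limit geodesics show that $m\geq1$, and Lemma \ref{lem_rank} shows that $m$ is finite.

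Let $\Omega$ be the set of formal expressions
$$\eta=f\,dh\wedge dg_1\wedge\dots\wedge dg_{m-1},$$
where $h\in\h$, the functions $f,g_i$ are Lipschitz on $A$, and $f$ is supported in $O$. By the support of $\eta$ we mean that of $f$. Such expressions pull back to bounded measurable forms under Lipschitz maps of boxes. Maximality of $m$, and Fubini's theorem on coordinate planes, give
\begin{equation}\label{eq_closed}
u^*d\eta=0\quad\text{almost everywhere}
\end{equation}
for every $\eta\in\Omega$ and every internal cube $u$ in $A$, of any dimension.

Let $l\in O$. A \emph{cycle at $l$} is a triple $\mu=(D,u,\theta)$. Here $u:D\to A$ is an internal cube of dimension $m+k$, and $\theta=d\theta_1\wedge\dots\wedge d\theta_k$ for Lipschitz functions $\theta_i$ on $D$. We require that $\theta$ vanish near $\partial D\cap u^{-1}(l)$. When $k=0$ we take $\theta=1$. Put
$$\mu(\eta)=\int_D\theta\wedge u^*\eta.$$
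Let $\spt\mu$ be the set of $b\in O$ such that every neighborhood of $b$ supports some $\eta\in\Omega$ with $\mu(\eta)\neq0$. It is closed in $O$ and contained in $u(D)$. By a partition of unity, if $\mu(\eta)\neq0$ then $\spt\mu$ meets the support of $\eta$.

\subsection{Slicing a folded cycle}

\begin{lemma}\label{lem_slice}
Let $\mu=(D,u,\theta)$ be a cycle at $l\in u(D)$, and let $t_*\in\R$. Let $\Phi$ be a fold of $X'$ into a collar $j$ such that $U_j$ misses $\R\times u(D)$. Put
$$c=\Phi\circ(\id\times u):D'=[t_*-1,t_*+1]\times D\to X.$$
There are $\delta>0$ and a neighborhood $N\subset O$ of $l$ with the following property. If $I$ is either of the intervals $(t_*-\delta,t_*)$ and $(t_*,t_*+\delta)$, there is a cycle $\mu'$ at $l$ such that:
\begin{enumerate}
\item For $\eta\in\Omega$ supported in $N$, and every smooth $\rho$ of integral one supported in $I$,
$$\mu'(\eta)=\int_{D'}\theta\wedge c^*\big(\rho(\tau)\,d\tau\wedge r^*\eta\big).$$
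\item $\bar I\times(N\cap\spt\mu')\subset c(D')$.
\item If $b\in N\cap\spt\mu$ and $\Phi$ is the identity near $(t_*,b)$, then $b\in\spt\mu'$.
\end{enumerate}
\end{lemma}

\begin{proof}
The cubes $c$ and $r\circ c$ are internal by Lemma \ref{lem_internal}. Regard $\theta$ as a form on $D'$, and let $B$ be the intersection of its support with $\partial D'$. We claim that for suitable $\delta<1$ and $N$, no $z\in B$ satisfies both $0<|\tau c(z)-t_*|<\delta$ and $rc(z)\in N$.

If not, there are $z_i\to z$ in $B$ with $\tau c(z_i)\neq t_*$, $\tau c(z)=t_*$ and $rc(z)=l$. Then $\tau$ is not locally constant at $c(z)$, so $c(z)=(t_*,l)$. This point is not in $U_j$, so $z=(t_*,q)$ with $u(q)=l$. Then $q$ lies in $\partial D$ and in the support of $\theta$, contrary to the definition of a cycle. This proves the claim.

Two choices of $\rho$ differ by $\psi'$, where $\psi$ is compactly supported in $I$. By the claim, the form $\theta\wedge c^*(\psi(\tau)\,r^*\eta)$ vanishes near $\partial D'$. By Stokes' theorem for Lipschitz maps, its differential has integral zero. In view of (\ref{eq_closed}), this says that the integral in (1) does not depend on $\rho$.

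Fix one $\rho$, let $\Psi$ be a primitive of it, and put
$$\mu'=\big(D',\ r\circ c,\ \theta\wedge d(\Psi\circ\tau\circ c)\big).$$
By the claim this is a cycle at $l$, and (1) holds.

The integrand in (1) vanishes at points that $c$ maps off the sheet, because $\tau\circ c$ is locally constant there. Let $t\in\bar I$ and $b\in N\cap\spt\mu'$. Taking $\rho$ supported near $t$ and $\eta$ supported near $b$, we find points of $c(D')$ arbitrarily close to $(t,b)$. Compactness gives (2).

In (3), the only preimage of $(t_*,b)$ under $\Phi$ is the point itself. By compactness, $c$ and $\id\times u$ have the same preimage of a small neighborhood of $(t_*,b)$, and they agree on it. Taking $\rho$ supported near $t_*$ gives $\mu'(\eta)=\pm\mu(\eta)$ for all $\eta$ supported near $b$.
\end{proof}

\begin{lemma}\label{lem_extend}
Let $W$ be a side of a separator $S$ of $X'$, and let $\mu$ be a cycle at $l$. Suppose that $b_i\to l$, where $b_i\in\spt\mu$ and $(t_*,b_i)\in W$. Then $(t,l)\in W\cup S$ for all $t$ near $t_*$.
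\end{lemma}

\begin{proof}
Write $\mu=(D,u,\theta)$; then $l\in u(D)$. Since $\R\times u(D)$ is separable, it misses $U_j$ for some collar $j$ of $S$. Apply Lemma \ref{lem_slice} to the fold with side $W$ into this collar, with either interval $I$. By (3), $b_i\in\spt\mu'$ for large $i$, so $l\in\spt\mu'$. By (2), $\bar I\times\{l\}$ lies in the image of the fold. It misses $U_j$, so it lies in $W\cup S$.
\end{proof}

\subsection{The proof of Theorem \ref{thm_split}}
Let $u:Q\to O$, $h=\si(t_0,\cdot)$ and $g$ realize the maximum $m$, where $\si\in\F$.

\emph{Step 1: a generic point.}
For each compact interval $T$ with rational endpoints, let $E_T$ be the closed set of $q\in Q$ such that $\si(t,u(q))=h(u(q))$ for all $t\in T$. The Jacobian of $(h,g)\circ u$ vanishes almost everywhere on each level set of $h\circ u$. So we can choose an interior point $q_0$ of $Q$ such that:
\begin{itemize}
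\item $(h,g)\circ u$ has invertible derivative at $q_0$;
\item $s=h(u(q_0))$ is an ordinary value of $\si$;
\item $q_0$ is a density point of every $E_T$ that contains it.
\end{itemize}
Put $l=u(q_0)$ and $S=S_s$. Shrink $Q$ around $q_0$ so that $q_0$ is the only preimage of $(s,g(l))$. Then $u^{-1}(l)=\{q_0\}$, and $\mu=(Q,u,1)$ is a cycle at $l$.

Let $\chi$ be a Lipschitz cutoff with small support that equals $1$ near $l$. Let $\zeta$ be a smooth function of integral one on $\R^m$, supported close enough to $(s,g(l))$. The degree formula gives $\mu(\chi\,\zeta(h,g)\,dh\wedge dg)=\pm1$. We may take $\zeta$ supported where the first coordinate exceeds $s$, or where it is less than $s$. So $l$ is a limit of points of $\spt\mu$ with $h>s$, and also of points of $\spt\mu$ with $h<s$.

Lemma \ref{lem_extend}, applied to the two sides $\{\si>s\}$ and $\{\si<s\}$, shows that $(t,l)\in S$ for all $t$ near $t_0$. Let $I_0$ be the largest interval containing $t_0$ with $I_0\times\{l\}\subset S$. It is closed and nondegenerate. By (\ref{eq_notin}) it has a finite endpoint $t_*$.

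For $t$ in the interior of $I_0$, the Lipschitz function $\si(t,u(\cdot))-h\circ u$ vanishes on a set with density one at $q_0$. So it has derivative zero there, and hence
\begin{equation}\label{eq_regular}
(\si(t,\cdot),g)\circ u\ \text{ has invertible derivative at }q_0.
\end{equation}

\emph{Step 2: a slice supported in a collar.}
Choose a collar $j$ of $S$ such that $U_j$ misses $\R\times u(Q)$. Let $\Phi$ be the fold with side $W=\{\si>s\}$ into it. Apply Lemma \ref{lem_slice} at $t_*$, with the interval $I$ that meets $I_0$, to obtain $c$, $N$ and $\mu'$.

The function $\tau\circ c$ is locally constant at the points that $c$ maps off the sheet, so it takes only countably many values there. Choose $t\in I$, in the interior of $I_0$, which is not one of these values. We claim that every neighborhood $N'$ of $l$ contains a point $b\in\spt\mu'$ with $(t,b)\in U_j$.

Define $\tilde\si=-\si_j$ on $U_j$, and $\tilde\si=\max\{\si-s,0\}$ elsewhere. Both expressions vanish on the frontier of $U_j$, so $\tilde\si$ is Lipschitz. On $\R\times u(Q)$, the function $\tilde\si\circ\Phi$ equals $\si-s$ in $W$ and $-d_{X'}(\cdot,S)$ outside $W$. Put $\tilde h=\tilde\si(t,\cdot)$. Consider the following maps of $(t',q)\in D'$ to $\R^{m+1}$:
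\begin{align*}
F_1&=(\tau c,\ \tilde hrc,\ grc), & F_2&=(\tau c,\ \tilde\si c,\ grc),\\
F_3&=(t',\ \tilde\si c,\ gu(q)), & F_4&=(t',\ \si(t,u(q))-s,\ gu(q)).
\end{align*}
We follow the preimage of $e=(t,0,g(l))$ through the linear homotopies between consecutive maps.
\begin{itemize}
\item $F_1$ and $F_2$ have the same first coordinate. Where it equals $t$, the map $c$ takes values in the sheet, so $F_1=F_2$.
\item $F_2$ and $F_3$ have the same second coordinate. Where it vanishes, $(t',u(q))$ lies in $S$ and is fixed by $\Phi$, so $F_2=F_3$.
\item $F_3$ and $F_4$ differ only in the second coordinate. Where $t'=t$, these coordinates have the same strict sign unless that of $F_4$ vanishes.
\end{itemize}
So throughout the homotopies, the preimage of $e$ is contained in $F_4^{-1}(e)$. By (\ref{eq_regular}), $(t,q_0)$ is an isolated point of $F_4^{-1}(e)$, with local degree $\pm1$. It is therefore an isolated point of $F_1^{-1}(e)$ with the same local degree. The rest of $F_1^{-1}(e)=F_3^{-1}(e)$ is a compact set on which $rc(t,q)=u(q)\neq l$.

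Choose a cutoff $\chi$ that equals $1$ near $l$, is supported in $N\cap N'$, and vanishes near the image of that compact set under $rc$. Choose $\rho$ and $\zeta$ of integral one, supported close enough to $t$ and to $(0,g(l))$. Take the support of $\zeta$ in the region where the first coordinate is negative. Put
$$\eta=\chi\,\zeta(\tilde h,g)\,d\tilde h\wedge dg.$$
Near the support of $\eta$ we have $\tilde h=-\si_j(t,\cdot)$, and $\si_j\in\F$. So $\eta$ may be regarded as an element of $\Omega$. By Lemma \ref{lem_slice}(1) and the degree formula for $F_1$, we get $\mu'(\eta)=\pm1$. Hence $\spt\mu'$ meets the support of $\eta$, and the claim follows.

\emph{Step 3: a second fold.}
We now have $b_i\to l$ in $N\cap\spt\mu'$ with $(t,b_i)\in U_j$. In particular $b_i\notin u(Q)$. By Lemma \ref{lem_slice}(2), $(t_*,b_i)\in c(D')$. This point is not in $\R\times u(Q)$, so it lies in $U_j$.

Apply Lemma \ref{lem_extend} to $\mu'$ and the side $U_j$ of $S$. It gives $(t',l)\in U_j\cup S$ for all $t'$ near $t_*$. Since $U_j$ misses $\R\times\{l\}$, these points lie in $S$. This contradicts the choice of $t_*$ as an endpoint of $I_0$.\qed

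\section{Rigidity in asymptotic cones}\label{sec_cones}

A set $M\subset V$ is a \emph{module} if each vertex outside $M$ is adjacent to all of $M$ or to none of it. Consider the condition:
\begin{enumerate}
\item[(R2$'$)] A module containing two distinct nonadjacent vertices contains the join factor of $V$ in which they lie.
\end{enumerate}
This follows from (R2). Indeed, let $a,b\in M$ be distinct and nonadjacent. A vertex outside $\st(a)$ that is adjacent to a vertex of $M$ must lie in $M$. By (R2), $M$ therefore contains $V\setminus\st(a)$. Now repeat along the complement graph.

In this section, $\Ga$ and $\Ga'$ have at least two vertices and satisfy (R1) and (R2$'$). By (R1), each link $\lk(v)$ is nonempty, its join factors are irreducible, and $\lk(v)^\perp=\{v\}$.

\begin{theorem}\label{thm_cone}
The cones $X$ and $X'$ have the same vertex cosets.
\end{theorem}

\subsection{Wild separators}
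A separator of $X$ is \emph{wild} if it is at finite Hausdorff distance from no separator of $X'$. This depends only on its parallelism class.

\begin{lemma}\label{lem_cross}
Consider a sheet of $X$ with height function $\tau$. Let $x$ be a point of a sheet of $X'$, with line $\ell'_x$ and separator $A'_x$. If $\tau|_{A'_x}$ is not locally constant at $x$, then $x$ lies in the first sheet, $\ell'_x\subset A_x$, and $\ell_x\subset A'_x$.
\end{lemma}

\begin{proof}
By Theorem \ref{thm_split}, $\tau$ is constant along each line of the second sheet. So at every point of $\ell'_x$, the function $\tau$ has the value $\tau(x)$ and is not locally constant. Thus $\ell'_x\subset A_x$. In particular, the height function of the second sheet, restricted to $A_x$, is not locally constant at $x$. Exchanging roles gives $\ell_x\subset A'_x$.
\end{proof}

Let $U=\lim x_nG'_v$ be a vertex coset of $X'$, where $(x_n)$ represents $x\in U$. A \emph{frame} for $U$ at $x$ consists of a sheet of type $\La_i$ based at $(x_n)$, for each join factor $\La_i$ of $\lk(v)$. We write $\ell'_i$ and $A'_i$ for their lines and separators through $x$. Since $\lk(v)^\perp=\{v\}$, Lemma \ref{lem_cosets} gives
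\begin{equation}\label{eq_frame}
U=\bigcap_iA'_i.
\end{equation}

A separator of $X$ that contains all the lines $\ell'_i$ of a frame is wild. Otherwise these lines would lie in a bounded neighborhood of a separator of $X'$, of type $\Theta^\perp$ say. Then $\lk(v)\subset\Theta^\perp$, so $\Theta\subset\{v\}$, whereas $\Theta$ is irreducible.

In the next three lemmas we fix a sheet of $X$, with height function $\tau$.

\begin{lemma}\label{lem_vertexdir}
Let $U$ be a vertex coset of $X'$, and suppose $\tau|_U$ is not locally constant at $x$. Then $x$ lies in the sheet, $\ell_x\subset U$, and $A_x$ contains the lines of every frame for $U$ at $x$. In particular $A_x$ is wild.
\end{lemma}

\begin{proof}
Apply Lemma \ref{lem_cross} to each sheet of the frame, and use (\ref{eq_frame}).
\end{proof}

\begin{lemma}\label{lem_dense}
The sheet has a dense set of points $x$ such that either $A_x$ is a separator of $X'$, or Lemma \ref{lem_vertexdir} applies at $x$ for some $U$.
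\end{lemma}

\begin{proof}
Apply Lemma \ref{lem_decomp}, in $X'$, to two nearby points on a line of the sheet. In the second case of that lemma, the Lipschitz function $\tau$ is nonconstant on a short nearby segment of a vertex coset, and we are done.

In the first case, Theorem \ref{thm_split} gives a height function $\si$ of $X'$ with $\si(t,a)=\varphi(t)$, where $\varphi$ is nonconstant between the two points. Choose $t$ there such that $\varphi'(t)\neq0$ and $s=\varphi(t)$ is ordinary. Say $\varphi'(t)>0$. Lemma \ref{lem_frontier} gives $\{t\}\times A\subset S_s$.

Let $\Sigma^+$ and $\Sigma^-$ be the parts of the strip of $\si$ where $\si>s$ and $\si<s$. They are connected, they miss $\{t\}\times A$, and their closures contain $S_s$. There is $t'>t$ such that $\varphi(t')>s$ and $\varphi$ is not locally constant at $t'$. So $\Sigma^+$ meets $\{\tau>t\}$. The frontier of the latter set lies in $\{t\}\times A$, so $\Sigma^+\subset\{\tau>t\}$. Likewise $\Sigma^-\subset\{\tau<t\}$. Hence $S_s$ lies in that frontier, and $S_s=\{t\}\times A$.
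\end{proof}

A coset through $x\in U$ is \emph{orthogonal} to $U$ if it lies in the factor $\{x\}\times U^\perp$ of $P(U)=U\times U^\perp$. A vertex coset through $x$ that lies in $P(U)$ is equal to $U$ or orthogonal to it.

\begin{lemma}\label{lem_wild}
Let $x$ be a point of the sheet.
\begin{enumerate}
\item If $A_x$ is not wild, then it is a separator of $X'$.
\item If $A_x$ is wild, then $\ell_x$ lies in a vertex coset $U$ of $X'$, and $A_x\subset P(U)$. Moreover $A_x$ contains the lines of every frame for $U$ at $x$, and every vertex coset of $X'$ through $x$ that is orthogonal to $U$.
\end{enumerate}
\end{lemma}

\begin{proof}
(1) By Lemmas \ref{lem_vertexdir} and \ref{lem_dense}, $A_x$ is a Hausdorff limit of separators of $X'$. These are parallel, so they are fibers $C\times\{b\}$ of a single product $C\times C^\perp$. As $C^\perp$ is complete, the limit is a fiber too.

(2) By the same lemmas, for a dense set of points $y$ in the sheet, $\ell_y$ lies in a vertex coset of $X'$. The lines are at finite distance from one another, so these cosets are all parallel. Passing to limits, every line of the sheet lies in a coset of this parallelism class. Let $U$ be the one containing $\ell_x$. Then the sheet lies in $P(U)$, and Lemma \ref{lem_vertexdir} gives the assertion about frames.

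By Lemma \ref{lem_vertexdir}, a vertex coset on which $\tau$ is nonconstant contains a line of the sheet, so it is parallel to $U$. Now let $C\ni x$ be a vertex coset orthogonal to $U$. On $U\times C$, the function $\tau$ then depends only on the first coordinate. So at each point of $C$ it has the value $\tau(x)$ and is not locally constant. Hence $C\subset A_x$.
\end{proof}

\subsection{Excluding wild separators}

\begin{proposition}\label{prop_nowild}
There are no wild separators.
\end{proposition}

\begin{proof}
Suppose that $\lim x_nG_{\La^\perp}$ is wild, where $\La$ is irreducible and $(x_n)$ represents $x$. For $\Theta\subset V$ put $X_\Theta=\lim x_nG_\Theta$. For each irreducible $\Theta$, fix a sheet of type $\Theta$ based at $(x_n)$, with line $\ell_\Theta$ through $x$. If $X_{\Theta^\perp}$ is wild, let $U_\Theta\supset\ell_\Theta$ be the vertex coset of $X'$ given by Lemma \ref{lem_wild}.

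\emph{Claim 1. If $X_{\Theta^\perp}$ is wild, then $X_a\subset U_\Theta$ for every $a\in\Theta$.}

Take a frame for $U_\Theta$ at $x$. By (\ref{eq_frame}) it suffices to show that $X_a\subset A'_i$ for each $i$. We use Lemma \ref{lem_wild} with the roles of the cones exchanged.

If $A'_i$ is not wild, it is a coset of $X$. It contains $\ell_\Theta$, so it contains $X_\Theta$ by Lemma \ref{lem_cosets}.

If $A'_i$ is wild, then $\ell'_i$ lies in a vertex coset $C$ of $X$. Since also $\ell'_i\subset X_{\Theta^\perp}$, we have $C\subset X_{\Theta^\perp}$. So $X_a$ is orthogonal to $C$, and Lemma \ref{lem_wild}(2) gives $X_a\subset A'_i$. This proves Claim 1.

Now put $U=U_\La$, fix a frame for $U$ at $x$, and let
$$M=\{a\in V\mid X_a\subset U\}.$$
By Claim 1, $\La\subset M$.

\emph{Claim 2. Let $a\in M$, and let $\Theta$ be a join factor of $\lk(a)$. Then either $M\subset\Theta^\perp$, or else $\Theta\subset M$ and $X_{\Theta^\perp}$ contains all the lines $\ell'_i$ of the frame.}

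The sets $U$ and $X_{\Theta^\perp}$ both contain the unbounded set $X_a$. If $X_{\Theta^\perp}$ is not wild, it is a coset of $X'$, so it contains $U$. If it is wild, it lies in $P(U_\Theta)$, so $U\subset P(U_\Theta)$. Then either $U=U_\Theta$, or $U$ is orthogonal to $U_\Theta$ and again $U\subset X_{\Theta^\perp}$.

If $U\subset X_{\Theta^\perp}$, then $M\subset\Theta^\perp$. If $U=U_\Theta$, the second alternative holds by Claim 1 and Lemma \ref{lem_wild}(2). This proves Claim 2.

By Claim 2, $M$ is a module. By (R2$'$) it contains the join factor $V_1$ of $V$ that contains $\La$.

Let $c\in V_1$. By (R1), $c$ has a neighbor $a\in V_1$. Let $\Theta$ be the join factor of $\lk(a)$ containing $c$. Since $c\in M\setminus\Theta^\perp$, Claim 2 shows that the lines $\ell'_i$ lie in $X_{\Theta^\perp}\subset X_{\lk(c)}$. Intersecting over $c\in V_1$, we find that they all lie in $X_{V_1^\perp}$. So this separator is wild.

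Let $z$ be any point of $X$, and take a sheet of type $V_1$ through $z$. Since $G=G_{V_1}\times G_{V_1^\perp}$, the separator $A_z$ is parallel to $X_{V_1^\perp}$. Hence it is wild, and $\ell_z$ lies in a vertex coset $U_z$ of $X'$.

The height function of the $i$th sheet of the frame is unbounded on $X_{V_1^\perp}$, hence on $A_z$. So its restriction to $A_z$ fails to be locally constant at some point $y$. By Lemma \ref{lem_cross}, with roles exchanged, $\ell_y$ lies in a coset parallel to $A'_i$. Thus $\ell_z$ lies in a bounded neighborhood of each $A'_i$, and therefore in a bounded neighborhood of $U$. So $U_z$ is parallel to $U$, and $z\in P(U)$.

We conclude that $X'=P(U)$. So $\Ga'$ is the star of a vertex, contrary to (R1).
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm_cone}]
By Proposition \ref{prop_nowild} and Lemma \ref{lem_wild}(1), the two cones have the same separators. By (\ref{eq_frame}) and Lemma \ref{lem_cosets}, a vertex coset $U$ of either cone is therefore a coset of the other. Being unbounded, it contains a vertex coset $C$ of the other cone. In turn $C$ is an unbounded coset of the first cone, contained in $U$. So $C=U$ by Lemma \ref{lem_cosets}.
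\end{proof}

\section{Vertex rigidity}\label{sec_vertex}

\subsection{Preservation of walls}

\begin{theorem}\label{thm_walls}
Suppose that $\Ga,\Ga'$ have at least two vertices and satisfy \textup{(R1)} and \textup{(R2$'$)}, and that all vertex groups have finite essential rank. Then every $L$-quasi-isometry $f:G\to G'$ induces a bijection $f_*$ of walls, such that $f(N(J))$ and $N(f_*J)$ are at Hausdorff distance at most $D=D(L,G,G')$. Two walls cross if and only if their images do.
\end{theorem}

\begin{lemma}\label{lem_diverge}
Assume \textup{(R1)}. Let $J\neq K$ be walls, let $y\in N(J)$, and let $k$ be a positive integer. There is $y'\in N(J)$ with $d(y,y')\leq k$ and $d(y',N(K))\geq k/2$.
\end{lemma}

\begin{proof}
If every wall cutting $N(J)$ cut $N(K)$, then $J$ and $K$ would have the same type by (R1). As $J$ would cut $N(K)$, this would force $J=K$. So some $w$ in the type of $N(J)$ is not in the type of $p_{N(J)}(N(K))$. The wall $J_1$ of $yG_w$ then does not cut $N(K)$, so $\pi_{J_1}$ is constant on $N(K)$. Choose $y''\in yG_w$ at distance $k$ from $y$. One of $y,y''$ has $d_{J_1}$-distance at least $k/2$ from $N(K)$.
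\end{proof}

\begin{proof}[Proof of Theorem \ref{thm_walls}]
A limit of carriers is the union of the vertex cosets at finite Hausdorff distance from a given one. By Theorem \ref{thm_cone}, every limit of $L$-quasi-isometries carries limits of carriers onto limits of carriers.

Let $x\in N(J)$. Call a wall $J'$ of $G'$ \emph{good for $(x,R)$} if each of the sets $f(N(J))$ and $N(J')$ meets the ball $B(f(x),R)$ in a subset of the $R/100$-neighborhood of the other. There is $R_0\geq100$, depending only on $L,G,G'$, such that a good wall exists for all $f,J,x$ and all $R\geq R_0$. Otherwise, rescaling a sequence of counterexamples by $R$ would contradict the previous paragraph.

Suppose $J'$ is good for $(x,R)$ and $J''$ is good for $(x',R')$, where $R\leq R'\leq2R$ and $d(f(x),f(x'))\leq R/10$. Choose $y\in N(J')$ within $R/100$ of $f(x)$. Every point of $N(J')$ within $R/2$ of $y$ is within $3R/100$ of $N(J'')$. By Lemma \ref{lem_diverge}, $J'=J''$.

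So the good wall does not depend on $R$. Taking $R$ large shows that it does not depend on $x$ either. Call it $f_*J$. Taking $R=R_0$ shows that $f(N(J))$ lies in the $R_0$-neighborhood of $N(f_*J)$. Applying this also to a quasi-inverse of $f$, and using Lemma \ref{lem_diverge}, we find that $f_*$ is a bijection and obtain the Hausdorff bound.

Finally, take the cone of $f$ with constant basepoints. For a wall $J$, let $U_J$ be the limit of a fixed member of $J$. Its image is a vertex coset through the basepoint whose parallel set is the limit of $N(f_*J)$. By Lemma \ref{lem_diverge}, this coset is $U_{f_*J}$. By Lemma \ref{lem_cosets}, $J$ cuts $N(K)$ if and only if $U_J\subset P(U_K)$. So $f_*$ and its inverse preserve crossing.
\end{proof}

\subsection{Reconstruction of the building}
Assume now that $\Ga$ and $\Ga'$ are rigid. The set $\W(x)$ contains one wall of each type, and two of its walls cross exactly when their types are adjacent. By (R1), their carriers intersect in $\{x\}$.

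\begin{lemma}\label{lem_connected}
For every $x\in G$ and every wall $J$, the walls of $\W(x)$ that do not cut $N(J)$ form a connected graph under crossing.
\end{lemma}

\begin{proof}
Let $v$ be the type of $J$, and let $\Theta\subset\st(v)$ be the set of types of the walls in $\W(x)$ that cut $N(J)$. If $x\in N(J)$ then $\Theta=\st(v)$, and (R2) applies.

Otherwise, let $J_1$ be the wall dual to the last edge of a geodesic from $x$ to $p_{N(J)}(x)$. Its type $w$ is not in $\st(v)$, and $\pi_{J_1}(x)\neq\pi_{J_1}(N(J))$. If $K\in\W(x)$ cuts $N(J)$, then $N(K)$ contains $x$ and meets $N(J)$, so $J_1$ crosses $K$. Hence $\Theta\subset\lk(w)\cap\st(v)$.

So $V\setminus\Theta$ contains the connected set $V\setminus\st(w)$. By (R1), each vertex of $\lk(w)$ has a neighbor in that set, and $w$ has a neighbor outside $\st(v)$. Thus $V\setminus\Theta$ is connected.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm_vertex}]
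Let $x\in G$. Suppose that two walls $K_1,K_2\in f_*\W(x)$ have disjoint carriers. Then some wall $J'$ cuts neither carrier, and $\pi_{J'}$ takes different values on them. By Lemma \ref{lem_connected} and Theorem \ref{thm_walls}, $K_1$ and $K_2$ are joined by a sequence of successively crossing walls, none of which equals or crosses $J'$. The map $\pi_{J'}$ is constant on each of their carriers, and consecutive carriers meet. This is a contradiction.

So the carriers of $f_*\W(x)$ meet pairwise, and hence have a common point $\bar f(x)$. Thus $f_*\W(x)\subset\W(\bar f(x))$, and $\Ga'$ has at least as many vertices as $\Ga$. By symmetry the numbers are equal, so
\begin{equation}\label{eq_W}
f_*\W(x)=\W(\bar f(x)).
\end{equation}
It follows that $\bar f$ is a well defined bijection that carries $N(J)$ onto $N(f_*J)$. The point $f(x)$ is within $D$ of each carrier through $\bar f(x)$. By (\ref{eq_bridge}), $d(f(x),\bar f(x))\leq|V|D$.

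By (R1), $xG_v$ is the intersection of the carriers $xG_{\st(w)}$ with $w\in\st(v)$. So $\bar f$ carries the members of $J$ onto the members of $f_*J$. A standard flat through $x$ is the set of points that can be reached from $x$ by moving along members of a given pairwise crossing subset of $\W(x)$. So $\bar f$ is flat-preserving.

For uniqueness, consider any flat-preserving bijection. It preserves heights in the poset of standard flats. It carries a flat $G_J\times G_K$ onto another such flat, taking rows and columns to rows and columns, so it does this by a product map. Any two members of a wall are joined by a sequence of members in which consecutive ones lie in a flat of this kind. Hence the bijection preserves walls, carriers, and the identifications between the members of a wall. If it is at finite distance from $f$, it induces $f_*$ by Lemma \ref{lem_diverge}. It then equals $\bar f$ by (\ref{eq_W}).
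\end{proof}

\section{Quasi-actions on graph products}\label{sec_actions}

\subsection{Blow-ups}
The two lemmas below are variations on constructions in \cite[Sections 5 and 8]{HK} and \cite[Theorem 8.22]{Gen}.

\begin{lemma}\label{lem_blowup}
Suppose the maps $\phi_J:G_J\to Z_J$ are quasi-isometries with common constants. Then the inclusion $G\to Y$ is a quasi-isometry. If the spaces $Z_J$ are proper, so is $Y$.
\end{lemma}

\begin{proof}
The inclusions $G_J\to M_J$ are uniformly bi-Lipschitz, with uniformly dense image. Each $\pi_J$ extends to a map $Y\to M_J$, which on $Y_E$ is a coordinate projection if $J$ cuts $E$, and is constant otherwise. On each $Y_E$, the sum $\sum_Jd(\pi_Jx,\pi_Jy)$ is at most $|V|$ times the product metric. So it is at most $|V|\,d_Y(x,y)$ on $Y$. For $x,y\in G$, following a reduced word shows that this sum is at least $d_Y(x,y)$. By (W1), $G\to Y$ is a bi-Lipschitz embedding.

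Each $E$ is uniformly dense in $Y_E$, so $G$ is coarsely dense in $Y$. For the same reason, a bounded set meets only finitely many of the $Y_E$. This gives properness.
\end{proof}

\begin{lemma}\label{lem_coordinates}
Suppose $\Ga=\Ga'$. For every $v$, and every wall $J$ of $G'$ of type $v$, let $\theta_J:G_v\to G'_J$ be a bijection. There is a flat-preserving bijection $G\to G'$, preserving types, whose restriction to each vertex coset is one of the $\theta_J$, up to a left translation of $G_v$.
\end{lemma}

\begin{proof}
For $x\in G'$ and $s\in G_v$, let $J$ be the wall of $xG'_v$. Define $x\cdot s\in xG'_v$ by
$$\theta_J^{-1}\pi_J(x\cdot s)=\big(\theta_J^{-1}\pi_J(x)\big)s.$$
This is a right action of $G_v$, simply transitive on each coset of type $v$. The actions of adjacent vertex groups commute, since they act on different factors of flats $G'_J\times G'_K$. So we obtain a transitive right action of $G$ on $G'$. A reduced word for $g$ gives a word for $1\cdot g$ with nontrivial syllables of the same types, which is again reduced. So the action is free, and $g\mapsto1\cdot g$ is the required map.
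\end{proof}

\subsection{Proofs of the main results}

\begin{proof}[Proof of Theorem \ref{thm_action}]
Replace each map of the quasi-action by the flat-preserving bijection given by Theorem \ref{thm_vertex}. The change is uniformly bounded, and by uniqueness the result is an action. It is by uniformly bi-Lipschitz bijections. By the last paragraph of Section \ref{sec_vertex}, it induces an action on $\bigsqcup_JG_J$.

Let $Z_J$ be the graph with vertex set $G_J$ in which $y,y'$ are adjacent if $d(hy,hy')=1$ for some $h\in H$. Let $\phi_J$ be the identity. The graph $Z_J$ contains the Cayley graph, and its edges join points at uniformly bounded distance. So these data are graphical and equivariant, the valences are uniformly bounded, and Lemma \ref{lem_blowup} applies. The inclusion $G\to Y$ is the required quasiconjugacy.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm_main}]
A quasi-isometry $H\to G$ gives a proper cobounded quasi-action $H\acts G$. Theorem \ref{thm_action} turns it into a geometric action $H\acts Y$.

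Conversely, suppose $H\acts Y$ is geometric. There are finitely many orbits of walls, hence finitely many isomorphism types of graphs $Z_J$. So we can choose bijections $\theta_J:G_v\to G_J$, where $v$ is the type of $J$, such that the maps $\phi_J\circ\theta_J$ are uniformly bi-Lipschitz. Pull the blow-up data back by the bijection of Lemma \ref{lem_coordinates}. This does not change $Y$ up to isometry, and the new data satisfy Lemma \ref{lem_blowup}. So $Y$, and hence $H$, is quasi-isometric to $G$.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor_class}]
Given a quasi-isometry $f$, equation (\ref{eq_W}) at $x=1$ defines a graph isomorphism $\alpha$. The bi-Lipschitz bijection $\bar f$ carries $G_v$ onto a coset of $G'_{\alpha(v)}$. The converse follows from Lemma \ref{lem_coordinates} and (W1).
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor_cat0}]
The vertex groups have finite asymptotic dimension, so $G$ is admissible. As above, $H$ acts on $G$ by uniformly bi-Lipschitz flat-preserving bijections, properly and with finitely many orbits. So there are finitely many orbits of pairs $(x,J)$ with $x\in N(J)$. Hence there are finitely many orbits of walls, and the stabilizer $H_J$ of a wall has finitely many orbits on $G_J$.

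In each case, $H_J\acts G_J$ is quasiconjugate to an isometric action on a proper $\cat(0)$ space $Z_J$, by the following results.
\begin{itemize}
\item An action on $\Z$ by uniform quasi-isometries is quasiconjugate to a simplicial action on a line \cite[Proposition 1.13]{HK}.
\item A cobounded quasi-action on a nonabelian free group is quasiconjugate to a simplicial action on a tree of bounded valence \cite[Theorem 1]{MSW}.
\item A cobounded quasi-action on a symmetric space of noncompact type is quasiconjugate to an isometric action, after rescaling the irreducible factors \cite{KL09}.
\item A transitive group of automorphisms of a connected locally finite graph of polynomial growth preserves a partition into finite blocks, on which it induces a finitely generated virtually nilpotent group with finite stabilizers \cite{Tro}. If $G_J\cong\Z^n$, apply this to a Rips graph on one orbit, for the metric from the proof of Theorem \ref{thm_action}. The induced group is quasi-isometric to $\Z^n$, so it is virtually $\Z^n$ and acts geometrically on $\R^n$.
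\end{itemize}
Let $\phi$ be the quasiconjugacy. Define $\phi_J(y)$ to be the circumcenter of the bounded set $\{h^{-1}\phi(hy)\mid h\in H_J\}$. Then $\phi_J$ is equivariant and at bounded distance from $\phi$.

In (a), suppose $Z_J$ is hyperbolic space of dimension $2$ or $3$. The group $H_J$ preserves the locally finite, coarsely dense set $\phi_J(G_J)$, so it acts through a uniform lattice. This lattice acts geometrically on a $\cat(0)$ cube complex, by the boundary criterion of \cite{BW}, using \cite{KM} in dimension $3$. Replace $Z_J$ by that complex and construct $\phi_J$ again. Whenever $Z_J$ is a cube complex, move $\phi_J(y)$ to the center of the smallest cube containing it, and subdivide. Then $\phi_J$ takes values in vertices.

Do this for one wall in each orbit, and transport the result by $H$. We obtain equivariant blow-up data satisfying Lemma \ref{lem_blowup}, so $H$ acts geometrically on the proper space $Y$. A blow-up in which every $Z_J$ is $\cat(0)$ is itself $\cat(0)$ \cite[Theorem 8.6]{HK}. In case (a), $Y$ is a cube complex and the action is cubical.
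\end{proof}

\begin{thebibliography}{MSW03}

\bibitem[AGM25]{AGM}
C.~Abbott, A.~Genevois, and E.~Mart\'inez-Pedroza.
Homotopy types of complexes of hyperplanes in quasi-median graphs and applications to right-angled Artin groups. arXiv:2503.08411.

\bibitem[AK00]{AK}
L.~Ambrosio and B.~Kirchheim.
Currents in metric spaces. \emph{Acta Math.}, 185:1--80, 2000.

\bibitem[BBP26]{BBP}
S.~Bader, O.~Bensaid, and H.~Petyt.
From branching quasiflats to flats in CAT(0) cube complexes. arXiv:2605.10248.

\bibitem[BKS08]{BKS}
M.~Bestvina, B.~Kleiner, and M.~Sageev.
The asymptotic geometry of right-angled Artin groups, I. \emph{Geom. Topol.}, 12:1653--1699, 2008.

\bibitem[BW12]{BW}
N.~Bergeron and D.~T. Wise.
A boundary criterion for cubulation. \emph{Amer. J. Math.}, 134:843--859, 2012.

\bibitem[Dav98]{Dav}
M.~W. Davis.
Buildings are CAT(0). In \emph{Geometry and cohomology in group theory}, London Math. Soc. Lecture Note Ser. 252, pages 108--123, 1998.

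\bibitem[DS05]{DS}
C.~Dru\c{t}u and M.~Sapir.
Tree-graded spaces and asymptotic cones of groups. \emph{Topology}, 44:959--1058, 2005.

\bibitem[Dym10]{Dym}
T.~Dymarz.
Bilipschitz equivalence is not equivalent to quasi-isometric equivalence for finitely generated groups. \emph{Duke Math. J.}, 154:509--526, 2010.

\bibitem[EH24]{EH}
A.~Escalier and C.~Horbez.
Graph products and measure equivalence: classification, rigidity, and quantitative aspects. arXiv:2401.04635.

\bibitem[Gen17]{Gen}
A.~Genevois.
Cubical-like geometry of quasi-median graphs and applications to geometric group theory. arXiv:1712.01618.

\bibitem[Gre90]{Gre}
E.~R. Green.
\emph{Graph products of groups}. PhD thesis, University of Leeds, 1990.

\bibitem[HK16]{HK}
J.~Huang and B.~Kleiner.
Groups quasi-isometric to RAAG's. arXiv:1601.00946. Numbering refers to the 2016 preprint.

\bibitem[HKS20]{HKS}
J.~Huang, B.~Kleiner, and S.~Stadler.
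Morse quasiflats II. arXiv:2003.08912.

\bibitem[Hua17]{Hua}
J.~Huang.
Quasi-isometric classification of right-angled Artin groups I: the finite out case. \emph{Geom. Topol.}, 21:3467--3537, 2017.

\bibitem[Kir94]{Kir}
B.~Kirchheim.
Rectifiable metric spaces: local structure and regularity of the Hausdorff measure. \emph{Proc. Amer. Math. Soc.}, 121:113--123, 1994.

\bibitem[KKL98]{KKL}
M.~Kapovich, B.~Kleiner, and B.~Leeb.
Quasi-isometries and the de Rham decomposition. \emph{Topology}, 37:1193--1211, 1998.

\bibitem[KL97]{KL97}
B.~Kleiner and B.~Leeb.
Rigidity of quasi-isometries for symmetric spaces and Euclidean buildings. \emph{Publ. Math. IH\'ES}, 86:115--197, 1997.

\bibitem[KL09]{KL09}
B.~Kleiner and B.~Leeb.
Induced quasi-actions: a remark. \emph{Proc. Amer. Math. Soc.}, 137:1561--1567, 2009.

\bibitem[KM12]{KM}
J.~Kahn and V.~Markovic.
Immersing almost geodesic surfaces in a closed hyperbolic three manifold. \emph{Ann. of Math.}, 175:1127--1190, 2012.

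\bibitem[Lau95]{Lau}
M.~R. Laurence.
A generating set for the automorphism group of a graph group. \emph{J. London Math. Soc.}, 52:318--334, 1995.

\bibitem[MSW03]{MSW}
L.~Mosher, M.~Sageev, and K.~Whyte.
Quasi-actions on trees I. Bounded valence. \emph{Ann. of Math.}, 158:115--164, 2003.

\bibitem[Ser89]{Ser}
H.~Servatius.
Automorphisms of graph groups. \emph{J. Algebra}, 126:34--60, 1989.

\bibitem[Tro85]{Tro}
V.~I. Trofimov.
Graphs with polynomial growth. \emph{Math. USSR-Sb.}, 51:405--417, 1985.

\bibitem[Wen11]{Wen}
S.~Wenger.
The asymptotic rank of metric spaces. \emph{Comment. Math. Helv.}, 86:247--275, 2011.

\end{thebibliography}

\end{document}
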